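\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\pa{\partial}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Incompressible limit of a one-dimensional granular gas:\\
inelastic rods behave like sticky ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ rods on a line which collide with a restitution coefficient $r<1$.
Ben-Naim, Chen, Doolen and Redner conjectured in 1999 that at large scales such a gas
behaves like the sticky gas, whatever the value of $r$. We prove this for the
deterministic dynamics, continued through inelastic collapse. For equally spaced rods
with independent bounded velocities, the temperature decays like $t^{-2/3}$ with a
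constant independent of $r$, and the velocity and mass distributions are asymptotically
those of the sticky gas. In the hydrodynamic scaling, the rods converge to the sticky
solution of the pressureless Euler system with non-overlapping constraint, for all
bounded data, if and only if $N(1-r)\to\infty$. The proof rests on a comparison principle
for a nonlinear function of the collisional pressure.
\end{abstract}

\section{Introduction}

A granular gas loses kinetic energy at each collision. Left alone, it cools down and forms
dense clusters. It may be described particle by particle, or as a continuum whose density
cannot exceed the packing density. The passage from the first description to the second is
delicate, because clustering creates strong correlations between the particles.

The simplest model consists of $N$ identical rods of length $a\geq0$ on a line. We let rod
$j$ occupy the interval $[x_j+(j-1)a,\,x_j+ja]$, so that the gap between rods $j$ and $j+1$
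is $g_j=x_{j+1}-x_j$. Denote by $u_j$ the velocity of rod $j$ and by $p_j$ the pressure in the
$j$-th gap, with $p_0=p_N=0$. The equations of motion are
\begin{equation}\label{eq:rods}
\dot x_j=u_j,\qquad \dot u_j=p_{j-1}-p_j,\qquad g_j\geq0,\quad p_j\geq0,\quad g_jp_j=0.
\end{equation}
The pressure is a sum of impulses. Each of them turns an approach speed $w=u_j-u_{j+1}>0$
into a separation speed $rw$, where $r\in[0,1)$ is the restitution coefficient.

The sticky gas, in which colliding rods stay together, is well understood. It is solved by
a convex envelope formula, and its continuum limit is pressureless gas dynamics
\cite{ERS,BG,NS}. For rods of positive length the limit is the system of \cite{BBCR},
\begin{equation}\label{eq:euler}
\pa_tn+\pa_x(nu)=0,\qquad \pa_t(nu)+\pa_x(nu^2+p)=0,\qquad
0\leq n\leq1,\quad p\geq0,\quad (1-n)p=0,
\end{equation}
see \cite{Ber,PW} and the recent particle derivation \cite{Pe}. With random initial
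velocities, the temperature of the sticky gas decays like $t^{-2/3}$ \cite{CPY,MP,Fr}.

When $r>0$ no such formula is available, and infinitely many collisions may occur in finite
time. This is the inelastic collapse \cite{BM,MY}. Ben-Naim, Chen, Doolen and Redner
\cite{BCDR} conjectured, from simulations and a scaling argument, that the large scale
behaviour is nevertheless that of the sticky gas for every $r<1$. Further simulations are
reported in \cite{SDR}. The closest rigorous result we know is due to Jabin and Rey
\cite{JR}. They derive pressureless gas dynamics from a one-dimensional inelastic Boltzmann
equation, that is, from a model in which molecular chaos is built in. In the quasi-elastic
regime where $N(1-r)$ stays bounded, one expects instead the kinetic equation of
\cite{BCP}. To our knowledge, the conjecture has not been proved for the particle system
for any fixed $r>0$. The purpose of this paper is to prove it.

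A related limit appears in the work of Hecht and Vauchelet \cite{HV} on tissue growth. They
impose the non-overlapping of cells through the singular pressure law
\begin{equation}\label{eq:HV}
p=\epsilon\frac{n}{1-n},
\end{equation}
and pass to the incompressible limit $\epsilon\to0$. The usual semiconvexity estimate is
not available to them. They replace it by a comparison argument with a weight which depends
nonlinearly on the pressure, a device which goes back to Crandall and Pierre \cite{CP}.
This yields the one-sided bound
\begin{equation}\label{eq:HVreg}
\pa_tn\geq-C\,\frac{n(1-n)}{t},
\end{equation}
uniformly in $\epsilon$. Now \eqref{eq:HV} is also the equation of state of a gas of rods,
with $\epsilon$ equal to the temperature \cite{To}. A cooling gas therefore performs the
incompressible limit by itself. In terms of the gap $g=1/n-1$, the bound \eqref{eq:HVreg}
with $C=1$ reads $\pa_tg\leq g/t$, and says that a closed gap never reopens. This is false for
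individual rods when $r>0$. We show that a suitable nonlinear function of the pressure
still obeys a comparison principle, and that this restores the bound for blocks of many
more than $1/(1-r)$ rods.

The paper is organized as follows. Section \ref{sec:main} defines the dynamics and states
the results. Section \ref{sec:estim} contains the a priori estimates and the existence of
global motions. The comparison principle and the regularizing effect are established in
Section \ref{sec:reg}. In Section \ref{sec:conv} we pass to the limit, first for free cooling
and then in the hydrodynamic scaling. Section \ref{sec:compl} deals with the complementary
relation and the strong convergence of the velocities.

\section{Main results}\label{sec:main}

Throughout the paper we write $\kappa=1-r\in(0,1]$, and the initial data satisfy
\begin{equation}\label{hypini}
x_1^0\leq\dots\leq x_N^0,\qquad |u_j^0|\leq M\quad(1\leq j\leq N),
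\end{equation}
for some $M>0$. The next definition allows collisions to accumulate and to be simultaneous.
It also includes the cutoff used in \cite{BCDR}, where collisions with approach speed below
a threshold $\delta\geq0$ are elastic. The model without cutoff corresponds to $\delta=0$.

\begin{defn}\label{def:motion}
A \emph{motion} is given by an at most countable, totally ordered set $(\mathcal C,\prec)$ of
collisions. Each $c\in\mathcal C$ has a time $t_c\geq0$, nondecreasing along $\prec$, an index
$i_c\in\{1,\dots,N-1\}$ and an impulse $J_c>0$, with $\sum_{t_c\leq t}J_c<\infty$ for all $t$. We set
\[
p_i(A)=\sum_{i_c=i,\ t_c\in A}J_c,\qquad
u_j(t)=u_j^0+(p_{j-1}-p_j)([0,t]),\qquad x_j(t)=x_j^0+\int_0^tu_j\,ds.
\]
The velocities $u(c^-)$ just before $c$ are defined in the same way, counting only the
collisions $c'\prec c$. We require that $x_1(t)\leq\dots\leq x_N(t)$ for all $t$ and that, for every
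$c$, with $i=i_c$,
\[
x_i(t_c)=x_{i+1}(t_c),\qquad w_c:=u_i(c^-)-u_{i+1}(c^-)>0,\qquad J_c=\frac{1+r_c}{2}\,w_c,
\]
where $r_c\in[0,r]$ if $w_c>\delta$, and $r_c\in[0,1]$ if $w_c\leq\delta$.
\end{defn}

Global motions exist for all data (Lemma \ref{lem:exist}). They need not be unique, since
simultaneous collisions may be resolved in different orders. Our results hold for all of them.

We denote by $\bar x(t)$, $\bar u(t)$ the positions and velocities of the sticky gas with the
same data. We use the following classical facts \cite{BG,NS}. The vector $\bar x(t)$ is the
Euclidean projection of $x^0+tu^0$ on the cone of nondecreasing vectors. Equivalently, its
partial sums form the greatest convex minorant of
\[
Y_k(t)=\sum_{j\leq k}(x_j^0+tu_j^0),\qquad 0\leq k\leq N.
\]
In the same way, the projection of $f\in L^2(0,1)$ on the cone of nondecreasing functions is the
derivative of the convex envelope of $y\mapsto\int_0^yf$. For $b\in\RR$ we set
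\[
F(t,b)=\sum_j(b-x_j(t))_+,\qquad \bar F(t,b)=\sum_j(b-\bar x_j(t))_+,\qquad
K(t,b)=\#\{j:\ |x_j^0-b|\leq Mt\}.
\]
Thus $\pa_b^2F$ and $\pa_b^2\bar F$ are the mass distributions of the two gases.

Our first result is deterministic and uniform in $N$.

\begin{thm}\label{TH1}
Assume \eqref{hypini}. Every motion has the following properties for all $t>0$.

{\rm(i)} Let $\delta=0$. Consider a block of $N_1$ consecutive rods and the block of the next $N_2$
rods, and denote by $\langle\cdot\rangle_1$, $\langle\cdot\rangle_2$ the averages over these blocks. Then
\begin{equation}\label{eq:oleinik}
\langle u(t)\rangle_2-\langle u(t)\rangle_1\leq
\frac{\langle x(t)\rangle_2-\langle x(t)\rangle_1}{t}
+\frac{M\ln2}{\kappa}\Big(\frac1{N_1}+\frac1{N_2}\Big).
\end{equation}

{\rm(ii)} For every $b\in\RR$ such that $\delta K(t,b)\leq M$,
\begin{equation}\label{eq:main}
0\leq F(t,b)-\bar F(t,b)\leq\frac{Mt}{\kappa}\ln\big(1+2\kappa K(t,b)\big).
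\end{equation}
\end{thm}

Inequality \eqref{eq:oleinik} is the particle form of \eqref{eq:HVreg}.

We turn to free cooling, for which we assume
\begin{equation}\label{hypcool}
\left\{
\begin{aligned}
&r<1\text{ is fixed},\qquad x_j^0=j,\\
&(u_j^0)_{j\in\ZZ}\text{ are i.i.d.},\quad \EE u_j^0=0,\quad \EE(u_j^0)^2=\sigma^2>0,\quad |u_j^0|\leq M.
\end{aligned}
\right.
\end{equation}
We write $\langle\cdot\rangle$ for the average over $1\leq j\leq N$, and $\Theta_N(t)=\langle u(t)^2\rangle$ for the
temperature. When the gas is observed at time $t$, the cutoff is assumed to satisfy
\begin{equation}\label{hypdelta}
\delta\,(4Mt+1)\leq M.
\end{equation}
The thermodynamic limit is taken before the limit $t\to\infty$. Precisely, $Q_N(t)\leadsto Q$ means
that there is a deterministic function $\omega(t)\to0$ such that, for each $t$, almost surely,
\[
\limsup_{N\to\infty}|Q_N(t)-Q|\leq\omega(t)
\]
for every choice of motions satisfying \eqref{hypdelta}. Let $B$ be a two-sided standard
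Brownian motion, and let
\[
\mathfrak m=\EE\max_{y\in\RR}\big(B(y)-y^2/2\big).
\]
Its numerical value is $\mathfrak m\approx0.996$, see \cite{JLM}.

\begin{thm}\label{TH2}
Assume \eqref{hypcool} and \eqref{hypdelta}.

{\rm(i)} The temperature satisfies $t^{2/3}\Theta_N(t)\leadsto\frac49\,\mathfrak m\,\sigma^{4/3}$.

{\rm(ii)} For every $\phi\in C^2(\RR)$ with $\phi'$ and $\phi''$ bounded,
$\langle\phi(t^{1/3}u(t))\rangle-\langle\phi(t^{1/3}\bar u(t))\rangle\leadsto0$.

{\rm(iii)} Let the motions depend measurably on the data, and let $j_0=\lfloor N/2\rfloor$. As $t\to\infty$ and
$N/t\to\infty$, the process
\[
z\mapsto t^{-2/3}\big(\#\{j:\ x_j(t)\leq j_0+t^{2/3}z\}-j_0\big)
\]
converges in finite-dimensional distributions to
$z\mapsto\operatorname{argmax}_y\big(\sigma B(y)-(y-z)^2/2\big)$.
\end{thm}

None of these limits depends on $r$. The limit process in (iii) is the one computed by
Groeneboom \cite{Gr}, and its jumps are the masses of the clusters.

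Finally, we consider rods of length and mass $1/N$, with parameters $r_N$ and $\delta_N$. For
$y\in(\frac{j-1}N,\frac jN]$ we set $X_N(t,y)=x_j(t)+y$ and $V_N^0(y)=u_j^0$. The function $X_N(t)$
is the quantile function of the density of the rods, so the $L^2(0,1)$ norm $\|\cdot\|$ below
measures quadratic Wasserstein distances. We let $p^N(dt,y)$ be the linear interpolation in
$y$ of the measures $p_k/N$ placed at $y=k/N$. We assume
\begin{equation}\label{hyphydro}
|x_j^0|\leq R,\qquad |u_j^0|\leq M,\qquad \delta_N\leq M/N,\qquad
X_N(0)\to X^0,\quad V_N^0\to V^0\ \text{ in }L^2(0,1).
\end{equation}
Let $X(t)$ be the projection of $X^0+tV^0$ on the closed convex set
$\{X\in L^2(0,1):\ \pa_yX\geq1\}$. This is the sticky solution of \eqref{eq:euler} in mass
coordinates, see \cite{PW}.

\begin{thm}\label{TH3}
Assume \eqref{hypini} and \eqref{hyphydro}, and let $\Lambda_N=N(1-r_N)$. For every motion and every $t>0$,
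\begin{equation}\label{eq:rate}
\|X_N(t)-X(t)\|\leq\|X_N(0)-X^0\|+t\|V_N^0-V^0\|
+\Big(4Mt(R+Mt)\frac{\ln(1+2\Lambda_N)}{\Lambda_N}\Big)^{1/2}.
\end{equation}
If $\Lambda_N\to\infty$, then $\pa_tX_N\to\pa_tX$ strongly in $L^2((0,T)\times(0,1))$ for all $T$, and $p^N$
converges vaguely to a measure $p\geq0$ on $[0,\infty)\times(0,1)$. We have
$\pa_t^2X+\pa_yp=0$ for $t>0$, together with the complementary relation
\begin{equation}\label{compl}
\Pi(t,\cdot)\,\big(\pa_yX(t,\cdot)-1\big)=0\quad\text{for all }t>0,
\qquad\text{where }\ \Pi(t,\cdot)=\int_{[0,t]}(t-s)\,p(ds,\cdot).
\end{equation}
Conversely, if $\Lambda_N$ is bounded along a subsequence and $r_c=r_N$ for all collisions, there
are data satisfying \eqref{hyphydro} for which $X_N(1)$ does not converge to $X(1)$.
\end{thm}

The rod length does not appear in \eqref{eq:rods}. Hence Theorem \ref{TH3}, read for the
function $X_N-y$, also gives the convergence of inelastic point particles to the sticky
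solution of pressureless gas dynamics.

The main difficulty is the following. A collision acts on the time-integrated pressure as
one step of over-relaxation for the discrete Laplacian, with parameter $1+r$. For $r=0$ such a
step obeys the maximum principle, but for $r>0$ it does not, and the steps occur in an order
which we do not control. We recover a comparison principle through a
nonlinear weight, a device which also appears in \cite{HV}. Here the weight is an exponential, and the monotone quantity is a total
variation.

Two limitations should be noted. The velocities must be bounded, which excludes Maxwellian
data from Theorem \ref{TH2}. We also make no attempt to find the optimal time at which the
sticky regime sets in when $r$ is close to $1$.

\section{A priori estimates}\label{sec:estim}

\subsection{Maximum principle}

The first lemma allows us to argue one collision at a time, even when collisions accumulate.

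\begin{lem}\label{lem:sum}
Let $\mathcal C'$ be an initial segment of $\mathcal C$ with finite total impulse. Let $z^0$ and $v_c$,
$c\in\mathcal C'$, be vectors with $|v_c|\leq CJ_c$, and set $z(c^-)=z^0+\sum_{c'\prec c}v_{c'}$. For every locally
Lipschitz function $\Phi$,
\[
\Phi\Big(z^0+\sum_{c\in\mathcal C'}v_c\Big)-\Phi(z^0)
=\sum_{c\in\mathcal C'}\big[\Phi(z(c^-)+v_c)-\Phi(z(c^-))\big].
\]
\end{lem}
\begin{proof}
Let $s_c=\sum_{c'\prec c}J_{c'}$ and $S=\sum_{\mathcal C'}J_c$. The intervals $I_c=(s_c,s_c+J_c)$ are disjoint
subsets of $(0,S)$ of total length $S$, so they cover $(0,S)$ up to a null set. The path
$\gamma(s)=z^0+\sum_cv_c\,|I_c\cap(0,s)|/J_c$ is Lipschitz, and goes from $z(c^-)$ to $z(c^-)+v_c$ on $I_c$.
It remains to integrate the derivative of the Lipschitz function $\Phi\circ\gamma$.
\end{proof}

\begin{lem}\label{lem:max}
For every convex $\phi$, the sum $\sum_j\phi(u_j)$ is nonincreasing along a motion. Moreover
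\begin{equation}\label{eq:bounds}
|u_j|\leq M,\qquad w_c\leq2M,\qquad \sum_{c\in\mathcal C}J_c\leq\frac{MN^2}{2}.
\end{equation}
\end{lem}
\begin{proof}
A collision replaces $(u_i,u_{i+1})$ by $((1-\alpha)u_i+\alpha u_{i+1},\ \alpha u_i+(1-\alpha)u_{i+1})$, where
$\alpha=\frac{1+r_c}2\in[0,1]$. This does not increase $\phi(u_i)+\phi(u_{i+1})$, and Lemma \ref{lem:sum} gives
the first claim. The choice $\phi(v)=(|v|-M)_+$ gives the first two bounds in \eqref{eq:bounds}.
Finally, the quantity $\sum_j(j-\frac{N+1}2)u_j$ increases by $J_c$ in the collision $c$, and its absolute
value is at most $MN^2/4$.
\end{proof}

\subsection{Continuation through collapse}

\begin{lem}\label{lem:exist}
Under \eqref{hypini}, for any prescribed admissible rule for $r_c$, there is a motion defined for
all times.
\end{lem}
\begin{proof}
We define collisions $c_\alpha$ by transfinite recursion. Suppose that they are defined for all
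$\alpha<\beta$. Lemma \ref{lem:max} applies to each proper initial segment, so the sum of their impulses is
finite. If $t_*=\sup_{\alpha<\beta}t_{c_\alpha}$ is infinite, we stop (we set $t_*=0$ if $\beta=0$). Otherwise the
formulas of Definition \ref{def:motion} provide ordered positions at time $t_*$, and velocities after
all the $c_\alpha$. Let the rods move freely from this state, until the first time $t\geq t_*$ at which
$g_i=0$ and $u_i>u_{i+1}$ for some $i$. The rods remain ordered until then. If there is no such
time, we stop. Otherwise, $c_\beta$ is the collision at time $t$ with the smallest such $i$.
The impulses are positive and their sum is finite, so the recursion stops at a countable ordinal.
\end{proof}

\subsection{Identities for the pressure}

Integrating \eqref{eq:rods} twice in time and summing over $j\leq k$, we obtain
\begin{equation}\label{eq:W}
W_k(t):=\sum_{j\leq k}x_j(t)=Y_k(t)-\Pi_k(t),\qquad
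\Pi_k(t):=\int_{[0,t]}(t-s)\,p_k(ds)\geq0.
\end{equation}
Since the positions are ordered, $W_k$ is convex in $k$ and $F(t,b)=\max_k(bk-W_k(t))$. A sequence
and its greatest convex minorant have the same Legendre transform, so
\begin{equation}\label{eq:hopf}
\bar F(t,b)=\max_{0\leq k\leq N}\big(bk-Y_k(t)\big).
\end{equation}
In particular $F\geq\bar F$. We also set $F^{\rm lin}(t,b)=\sum_{x_j^0\leq b}(b-x_j^0-tu_j^0)$, and we denote by
$|\cdot|$ the Euclidean norm of $\RR^N$.

\begin{lem}\label{lem:virial}
For every motion and every $t>0$,
\begin{gather}
\int_0^t(t-s)|u(s)|^2ds=\frac12|x(t)|^2-\frac12|x^0|^2-t\,x^0\cdot u^0
=\int_\RR(F-F^{\rm lin})(t,b)\,db,\label{eq:virial}\\
|x(t)-\bar x(t)|^2\leq2\int_\RR(F-\bar F)(t,b)\,db.\label{eq:L2}
\end{gather}
The identities \eqref{eq:virial} also hold for $\bar x$, $\bar u$, $\bar F$.
\end{lem}
\begin{proof}
The function $x$ is Lipschitz and $u$ has bounded variation. Hence
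\[
\frac{d}{dt}(x\cdot u)=|u|^2+\sum_jx_j(p_{j-1}-p_j)=|u|^2+\sum_kg_kp_k=|u|^2,
\]
which gives the first equality in \eqref{eq:virial}. For the second one, we integrate
$F-F^{\rm lin}$ term by term over $(-\infty,b_1)$ with $b_1$ large. The terms containing $b_1$ cancel, because
$\sum_jx_j(t)=\sum_j(x_j^0+tu_j^0)$. The same argument applies to the sticky gas, whose finitely many
collisions conserve momentum and involve rods with equal $\bar x_j$.

By subtraction, $2\int(F-\bar F)\,db=|x|^2-|\bar x|^2$. Let $\bar W_k$ be the partial sums of $\bar x$. By
\eqref{eq:W}, $W$ is a convex minorant of $Y$. Hence $W\leq\bar W$, with equality for $k=0$ and $k=N$.
Summation by parts gives
\[
\bar x\cdot(x-\bar x)=\sum_{k=1}^{N-1}(\bar W_k-W_k)(\bar x_{k+1}-\bar x_k)\geq0,
\]
and therefore $|x-\bar x|^2\leq|x|^2-|\bar x|^2$.
\end{proof}

By \eqref{eq:W}, the quantity \eqref{eq:virial} also equals $\frac12|x-x^0|^2+\sum_kg_k(0)\Pi_k$. For equally
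spaced rods of unit length and density $n$ we have $g_k(0)=(1-n)/n$. Thus \eqref{eq:virial} is an
averaged form of the law \eqref{eq:HV} with $\epsilon=\Theta_N$, up to an inertial term. It will allow us to
deduce the temperature from the positions alone.

\section{Comparison principle and regularizing effect}\label{sec:reg}

Fix $t>0$ and an affine function $k\mapsto\ell_k$. For $0\leq s\leq t$ and $0\leq k\leq N$, we consider one of the
two quantities
\begin{align}
D_k(s)&=\sum_{j\leq k}\big(x_j(s)-s\,u_j(s)\big)-\ell_k,&\tau(s)&=s,\label{eq:Da}\\
D_k(s)&=\ell_k-\sum_{j\leq k}\big(x_j(s)+(t-s)u_j(s)\big),&\tau(s)&=t-s.\label{eq:Db}
\end{align}
Let $D_k^0$ be the value computed from $(x^0,u^0)$ at $s=0$. In both cases, \eqref{eq:rods} gives
\[
D_k(s)=D_k^0+\int_{[0,s]}\tau\,dp_k.
\]
So $D$ is constant during free flights, and a collision $c$ only modifies $D_{i_c}$, which increases by
$\tau(t_c)J_c$. In particular Lemma \ref{lem:sum} applies to $D$. We introduce the weight
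\[
Z_k=e^{\lambda D_k},\qquad\lambda=\frac{\kappa}{Mt}.
\]

\begin{lem}[Comparison principle]\label{lem:comp}
Let $c$ be a collision with $t_c\leq t$, let $i=i_c$, and let $Z_i$, $Z_i'$ be the values before and after $c$.
If $r_c\leq r$, the quantity
\[
|Z_i-Z_{i-1}|+|Z_{i+1}-Z_i|
\]
does not increase in the collision. If $r_c>r$, it increases by at most $\frac{\kappa\delta}{2M}(Z_i'-Z_i)$.
\end{lem}
\begin{proof}
Since $x_i(t_c)=x_{i+1}(t_c)$, just before the collision we have
\[
D_{i-1}+D_{i+1}-2D_i=\tau(t_c)\,w_c=:2h,
\]
and $0\leq h\leq Mt$ by \eqref{eq:bounds}. Let $d=\frac12(D_{i-1}+D_{i+1})$. As $\tau(t_c)J_c=(1+r_c)h$, the
collision moves $D_i$ from $d-h$ to $d+r_ch$. With $\theta=\lambda h\in[0,\kappa]$ and $Z_*=e^{\lambda d}$, this reads
\[
Z_i=Z_*e^{-\theta},\qquad Z_i'=Z_*e^{r_c\theta}.
\]
By convexity, $Z_*\leq A:=\frac12(Z_{i-1}+Z_{i+1})$. The quantity in the statement equals
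\[
\max\big(|Z_{i+1}-Z_{i-1}|,\ 2|Z_i-A|\big).
\]
Since $Z_i\leq A$ and $Z_i\leq Z_i'$, its increase is at most
\begin{equation}\label{eq:incr}
2\,(Z_i+Z_i'-2A)_+\leq2Z_*\big(e^{-\theta}+e^{r_c\theta}-2\big)_+.
\end{equation}
If $r_c\leq r$, we use $\cosh v\leq e^{v^2/2}$ and $\theta\leq\kappa$ to get
\[
e^{-\theta}+e^{r_c\theta}\leq e^{-\theta}+e^{r\theta}
=2e^{-\kappa\theta/2}\cosh\Big(\frac{1+r}{2}\theta\Big)\leq2e^{\theta(\theta-\kappa)/2}\leq2.
\]
Thus \eqref{eq:incr} vanishes. If $r_c>r$, then $w_c\leq\delta$ and $\theta\leq\kappa\delta/(2M)$. For $v\leq e^\theta$ we have
\[
e^{-\theta}+v-2\leq\tanh(\theta/2)\,(v-e^{-\theta}),
\]
because equality holds at $v=e^\theta$ and the left hand side has the larger slope. Taking
$v=e^{r_c\theta}$, we see that \eqref{eq:incr} is at most $\theta\,(Z_i'-Z_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH1}]
{\it 1st step. The regularizing effect.}
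Let the blocks be $k_1<j\leq k$ and $k<j\leq k_2$. We use \eqref{eq:Da}, with $\ell$ chosen so that
$D_{k_1}(t)=D_{k_2}(t)=0$, and we consider
\[
\mathcal U=\sum_{k_1<j\leq k_2}|Z_j-Z_{j-1}|-Z_{k_1}-Z_{k_2}.
\]
As $\delta=0$, Lemma \ref{lem:comp} shows that collisions with $k_1<i_c<k_2$ do not increase $\mathcal U$. A
collision with $i_c\in\{k_1,k_2\}$ increases the sum by at most the increment of $Z_{i_c}$, so it does not
increase $\mathcal U$ either. The other collisions have no effect.

The sequence $D^0$ is convex. Hence $Z^0$ is positive, and first nonincreasing and then
nondecreasing in $j$, so that $\mathcal U^0\leq0$. By Lemma \ref{lem:sum}, $\mathcal U(t)\leq0$. Since
$Z_{k_1}(t)=Z_{k_2}(t)=1$, we deduce $2(Z_k(t)-1)\leq2$, that is $D_k(t)\leq Mt\ln2/\kappa$. Finally,
\[
D_k(t)=\frac{N_1N_2}{N_1+N_2}\big(\langle x-tu\rangle_1-\langle x-tu\rangle_2\big),
\]
and \eqref{eq:oleinik} follows.

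\medskip
{\it 2nd step. Comparison with the sticky gas.}
We already know that $F\geq\bar F$. We use \eqref{eq:Db} with $\ell_k=bk-\bar F(t,b)$. By \eqref{eq:hopf},
\[
\max_kZ_k^0=1,\qquad Z_{\max}:=\max_kZ_k(t)=e^{\lambda(F-\bar F)(t,b)}.
\]
Let $\mathcal K=\{j:|x_j^0-b|\leq Mt\}$ and $K=\#\mathcal K$, and consider
\[
\mathcal V=Z_0+\sum_{j=1}^N|Z_j-Z_{j-1}|+Z_N.
\]
Clearly $\mathcal V(t)\geq2Z_{\max}$.

We have $D_j^0-D_{j-1}^0=b-x_j^0-tu_j^0$. This increment is positive when $x_j^0<b-Mt$, so these
indices and the term $Z_0$ contribute at most $1$ to $\mathcal V^0$. Likewise, the indices with $x_j^0>b+Mt$
and the term $Z_N$ contribute at most $1$. For $j\in\mathcal K$ the increment has modulus at most $2Mt$, whence
$|Z_j^0-Z_{j-1}^0|\leq2\kappa$. Therefore
\[
\mathcal V^0\leq2+2\kappa K.
\]

Consider a collision with $t_c\leq t$ and $i=i_c\notin\mathcal K$. Then $x_i(t_c)=x_{i+1}(t_c)$ lies at distance more
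than $M(t-t_c)$ from $b$. So $D_i-D_{i-1}$ and $D_{i+1}-D_i$ have the sign of $b-x_i(t_c)$, both before and
after the collision, and $\mathcal V$ is unchanged. For $i_c\in\mathcal K$ we apply Lemma \ref{lem:comp}. Summing
with Lemma \ref{lem:sum}, and using $\delta K\leq M$, we obtain
\[
2Z_{\max}\leq2+2\kappa K+\frac{\kappa\delta}{2M}\sum_{i\in\mathcal K,\ i<N}\big(Z_i(t)-Z_i^0\big)
\leq2+2\kappa K+\frac\kappa2Z_{\max}.
\]
If $K=0$, the first inequality gives $Z_{\max}\leq1$. If $K\geq1$, then
$Z_{\max}\leq(1+\kappa K)/(1-\kappa/4)\leq1+2\kappa K$. Taking logarithms proves \eqref{eq:main}.
\end{proof}

\section{Convergence}\label{sec:conv}

In this section we prove Theorem \ref{TH2}, and the assertions of Theorem \ref{TH3} about the positions.

\subsection{Free cooling}

Assume \eqref{hypcool}. For $j\in\ZZ$, let $(S_k^j)_{k\in\ZZ}$ be the two-sided random walk defined by $S_0^j=0$ and
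$S_k^j-S_{k-1}^j=-u_{j+k}^0$. We set
\[
H_t^j(\beta)=\max_{k\in\ZZ}\Big(\beta k-\frac{k(k+1)}2+tS_k^j\Big).
\]
The increments of $k\mapsto bk-Y_k(t)$ are positive for $k<b-Mt$ and negative for $k>b+Mt$. Hence
\eqref{eq:hopf} gives, for $0\leq j\leq N$,
\begin{equation}\label{eq:H}
\bar F(t,b)=bj-Y_j(t)+H_t^j(b-j)\qquad\text{if }Mt+1\leq b\leq N-Mt.
\end{equation}
The following invariance principle is standard. We include the proof because we need
convergence of expectations.

\begin{lem}\label{lem:donsker}
As $t\to\infty$, the process $G_t(z)=t^{-4/3}H_t^0(t^{2/3}z)$ converges in law, for locally uniform
convergence in $z$, to
\[
G(z)=\max_{y\in\RR}\big(zy-y^2/2+\sigma B(y)\big).
\]
Moreover, $t^{-4/3}\int_0^1\EE H_t^0(\beta)\,d\beta\to\mathfrak m\,\sigma^{4/3}$.
\end{lem}
\begin{proof}
We have
\[
G_t(z)=\max_{y\in t^{-2/3}\ZZ}\Big(zy-\frac{y^2}2-\frac{t^{-2/3}y}2+t^{-1/3}S^0_{t^{2/3}y}\Big).
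\]
Let $t\geq1$, $|z|\leq A$, and $\chi_l=t^{-1/3}\max\{|S_k^0|:\ |k|\leq2^{l+1}t^{2/3}\}$. Doob's inequality gives
$\EE\chi_l^2\leq16\sigma^22^l$. If $2^l\geq4A+2$, then on $2^l\leq|y|\leq2^{l+1}$ the maximized expression is at most
$\chi_l-4^{l-1}\leq4^{-l}\chi_l^2$. At $y=0$ it vanishes. So, for large $L$, restricting the maximum to
$|y|\leq2^L$ changes $G_t$, uniformly on $[-A,A]$, by a quantity whose expectation is at most
$32\sigma^22^{-L}$. The same holds for $G$.

By Donsker's theorem, the restricted maxima converge in law in $C([-A,A])$, and their sup norms
are bounded in $L^2$. This proves the convergence in law, and the uniform integrability of
$\sup_{|z|\leq A}G_t(z)$. Hence $t^{-4/3}\int_0^1\EE H_t^0(\beta)\,d\beta\to\EE G(0)$, and
$\EE G(0)=\mathfrak m\,\sigma^{4/3}$ by Brownian scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}]
We have $K(s,b)\leq2Ms+1$. By \eqref{hypdelta}, the estimate \eqref{eq:main} thus holds for all $s\leq2t$ and all
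$b$. It gives, with $C$ depending only on $M$ and $r$,
\begin{equation}\label{eq:err}
0\leq(F-\bar F)(s,b)\leq Ct\ln(2+t),\qquad s\leq2t.
\end{equation}
Moreover $F=\bar F=F^{\rm lin}$ for $b\notin[1-Ms,N+Ms]$.

\medskip
{\it 1st step. The temperature.}
Let $A_N(s)=\int_0^s(s-s')\Theta_N(s')\,ds'$. By \eqref{eq:virial},
\[
A_N(s)=\frac1N\int(\bar F-F^{\rm lin})(s,b)\,db+\frac1N\int(F-\bar F)(s,b)\,db.
\]
For $b\in[j,j+1)$ with $0\leq j\leq N$, we have $F^{\rm lin}(s,b)=bj-Y_j(s)$. So, by \eqref{eq:H}, the first integrand
equals $H_s^j(b-j)$, except on a set of $b$ whose length is bounded independently of $N$, and on which
$0\leq\bar F-F^{\rm lin}\leq2MsK(s,b)$. By the ergodic theorem, the first term converges almost surely to
$\int_0^1\EE H_s^0(\beta)\,d\beta$ as $N\to\infty$. The null set does not depend on the motions. The second term is
controlled by \eqref{eq:err}. With Lemma \ref{lem:donsker} we deduce, for each fixed $\rho\in(0,2]$,
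\begin{equation}\label{eq:A}
t^{-4/3}A_N(\rho t)\leadsto c_0\,\rho^{4/3},\qquad c_0=\mathfrak m\,\sigma^{4/3}.
\end{equation}
By Lemma \ref{lem:max}, $A_N''=\Theta_N$ is nonincreasing. For $h=\theta t$ and $0<\theta\leq1/4$, it follows that
\[
A_N(t+2h)-2A_N(t+h)+A_N(t)\leq h^2\,\Theta_N(t)\leq A_N(t)-2A_N(t-h)+A_N(t-2h).
\]
We divide by $\theta^2t^{4/3}$ and use \eqref{eq:A}. The two bounds have the limits
\[
c_0\,\theta^{-2}\big[(1\pm2\theta)^{4/3}-2(1\pm\theta)^{4/3}+1\big],
\]
which both tend to $\frac49c_0$ as $\theta\to0$. This proves (i). The same proof gives (i) for
$\bar\Theta_N=\langle\bar u^2\rangle$.

\medskip
{\it 2nd step. The velocity distribution.}
We may assume $|\phi'|\leq1$ and $|\phi''|\leq2$. Let $\phi_t(v)=\phi(t^{1/3}v)$, let $h=\theta t$ with $0<\theta\leq1$, and set
\[
v=\frac1h\int_t^{t+h}u(s)\,ds,\qquad \bar v=\frac1h\int_t^{t+h}\bar u(s)\,ds.
\]
For convex $\psi$, Jensen's inequality and Lemma \ref{lem:max} give $\langle\psi(v)\rangle\leq\langle\psi(u(t))\rangle$. Applying this
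to the convex functions $t^{2/3}v^2\pm\phi_t(v)$, we find
\begin{equation}\label{eq:order}
\big|\langle\phi_t(u(t))\rangle-\langle\phi_t(v)\rangle\big|\leq t^{2/3}\big(\Theta_N(t)-\langle v^2\rangle\big).
\end{equation}
The same inequality holds for the sticky gas. Averaging $\bar u(s)$, $s\leq t+h$, over the clusters present at
time $t+h$ gives $\bar u(t+h)$. The same is then true of $\bar v$, so that
\[
\bar\Theta_N(t+h)\leq\langle\bar v^2\rangle\leq\bar\Theta_N(t).
\]
Next, $v=(x(t+h)-x(t))/h$, and similarly for $\bar v$. By \eqref{eq:L2} and \eqref{eq:err},
\[
\limsup_{N\to\infty}\ t^{2/3}\langle(v-\bar v)^2\rangle\leq C\theta^{-2}t^{-1/3}\ln(2+t).
\]
Hence $\langle\phi_t(v)\rangle-\langle\phi_t(\bar v)\rangle\leadsto0$ and $t^{2/3}(\langle v^2\rangle-\langle\bar v^2\rangle)\leadsto0$. By the first step, the right hand
sides of \eqref{eq:order} and of its sticky analogue are asymptotically at most
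$\frac49c_0\big(1-(1+\theta)^{-2/3}\big)$. Letting $\theta\to0$ proves (ii).

\medskip
{\it 3rd step. The mass distribution.}
With $b=j_0+t^{2/3}z$, set
\[
f_t(z)=t^{-4/3}\big(F(t,b)-bj_0+Y_{j_0}(t)\big).
\]
This function is convex, and its right derivative is the process in (iii). By \eqref{eq:H},
\eqref{eq:err} and Lemma \ref{lem:donsker}, $f_t$ converges in law to $G$, for locally uniform convergence. For
fixed $z$, the maximum defining $G(z)$ is almost surely attained at a single point \cite[Lemma 2.6]{KP}. Then
$G$ is differentiable at $z$, and $G'(z)$ is this point. Convergence of convex functions implies
convergence of their right derivatives at every point where the limit is differentiable. The
continuous mapping theorem now gives (iii).
\end{proof}

\subsection{Hydrodynamic limit}

Assume \eqref{hyphydro}. Since $K\leq N$, the estimate \eqref{eq:main} holds for all $b$, and $F=\bar F$ when
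$|b|>R+Mt$. By \eqref{eq:L2},
\[
\frac1N|x(t)-\bar x(t)|^2\leq4Mt(R+Mt)\,\frac{\ln(1+2\Lambda_N)}{\Lambda_N}.
\]
The function equal to $\bar x_j(t)+y$ on the $j$-th cell is the projection of $X_N(0)+tV_N^0$ on
$\{\pa_yX\geq1\}$. Projections on closed convex sets are contractions, and \eqref{eq:rate} follows.

We now prove the last assertion of Theorem \ref{TH3}. Let $\Lambda_N\leq\Lambda$ along a subsequence. Choose
$0<\mu\leq1/4$ with $\mu\Lambda\leq1/4$, and let $m=2\lfloor\mu N\rfloor$. The first $m$ rods start from $x_j^0=0$. The left half
of them have velocity $1$, and the right half have velocity $-1$. The other rods are at rest at $x_j^0=2$.
The two groups do not interact up to time $1$, and the limit data give $X(1)=X^0$.

A collision decreases $|u|^2$ by $\frac12(1-r_N^2)w_c^2=(1-r_N)w_cJ_c\leq2(1-r_N)J_c$. By \eqref{eq:bounds}, applied to
the first group, the total loss up to time $1$ is at most $(1-r_N)m^2\leq m/2$. So $|u(s)|^2\geq m/2$ for
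$s\leq1$, and \eqref{eq:virial} gives $\sum_{j\leq m}x_j(1)^2\geq m/2$. Therefore
$\liminf\|X_N(1)-X(1)\|^2\geq\mu>0$ along the subsequence.

\section{Complementary relation}\label{sec:compl}

It remains to prove the assertions of Theorem \ref{TH3} about the pressure and the velocities. We assume
$\Lambda_N\to\infty$, and we write $\xi_N=X_N-y$, $\xi=X-y$ and $\xi^0=X^0-y$.

\medskip
{\it 1st step. The pressure.}
By \eqref{eq:W},
\[
\int_{[0,t]}(t-s)\,p^N(ds,y)=\int_0^y\big(\xi_N(0)+tV_N^0-\xi_N(t)\big)\,dy'.
\]
By \eqref{eq:rate}, the right hand side converges locally uniformly to
\begin{equation}\label{eq:Pi}
\Pi(t,y)=\int_0^y\big(\xi^0+tV^0-\xi(t)\big)\,dy'.
\end{equation}
In particular $\Pi$ is nonnegative and nondecreasing in $t$. We extend these functions by $0$ for $t<0$.
Then $p^N$ converges to $p=\pa_t^2\Pi$ in the sense of distributions, hence vaguely, since $p^N\geq0$.
Differentiating \eqref{eq:Pi} gives $\pa_t^2X+\pa_yp=0$ for $t>0$.

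The function $\Pi(t,\cdot)$ is the difference between $y\mapsto\int_0^y(\xi^0+tV^0)$ and its convex envelope. It
vanishes at $y=0$ and $y=1$, and the envelope is affine on each component of the open set
$O_t=\{\Pi(t,\cdot)>0\}$. So $\xi(t)$ is constant on each of these components, which is \eqref{compl}.

\medskip
{\it 2nd step. The velocities.}
We first recover a known orthogonality property of the sticky solution \cite{NS,CSW}. The map
$t\mapsto\xi(t)$ is Lipschitz with values in $L^2(0,1)$. Let $t>0$ be a time at which it is differentiable. Then
\[
\Gamma(y):=\pa_t\Pi(t,y)=\int_0^y\big(V^0-\pa_t\xi(t)\big)\,dy'
\]
vanishes outside $O_t$, because there $s\mapsto\Pi(s,y)$ has a minimum at $s=t$. Hence $\Gamma'=0$ almost
everywhere outside $O_t$, and $\Gamma'$ has zero mean on each component of $O_t$. Thus $V^0-\pa_t\xi(t)$ is
orthogonal to every function of $L^2(0,1)$ which is constant on each component of $O_t$.

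Since $O_t\subset O_s$ for $s\geq t$, both $\xi(t)$ and $\pa_t\xi(t)$ are such functions. For almost every $t$, we obtain
\[
\frac{d}{dt}\frac12\|\xi\|^2=\int_0^1\xi\,V^0dy,\qquad
\frac{d}{dt}\int_0^1\xi\,V^0dy=\|\pa_t\xi\|^2.
\]
Integrating twice gives
\[
\int_0^t(t-s)\|\pa_t\xi(s)\|^2ds=\frac12\|\xi(t)\|^2-\frac12\|\xi^0\|^2-t\int_0^1\xi^0V^0dy.
\]
By \eqref{eq:virial}, $\xi_N$ satisfies the same identity with its own data. By \eqref{eq:rate}, the right
hand sides converge, so
\[
\int_0^t(t-s)\|\pa_t\xi_N(s)\|^2ds\ \longrightarrow\ \int_0^t(t-s)\|\pa_t\xi(s)\|^2ds.
\]
The sequence $\pa_t\xi_N$ is bounded and converges weakly to $\pa_t\xi$. It therefore converges strongly in $L^2$
with weight $t-s$. Taking $t=T+1$ gives the strong convergence on $(0,T)\times(0,1)$, and completes the
proof of Theorem \ref{TH3}.\qed

\end{document}
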